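\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}
\usepackage[top=3.5cm, bottom=4cm, right=2.5cm, left=2.5cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}

\title[A linear curvature gap]{A linear curvature gap for embedded\\ minimal hypersurfaces of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
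\subjclass[2020]{Primary 53C42; Secondary 53C24, 58J50}
\keywords{Minimal hypersurface, Clifford hypersurface, second pinching problem, Jacobi operator, hypercontractivity}

\begin{document}

\begin{abstract}
Let $M^n$ be a closed embedded minimal hypersurface of the unit sphere $\Sph^{n+1}$, and let $S$ be the squared norm of its second fundamental form. We prove that
\[
\max_M S>(1+10^{-10})\,n
\]
unless $M$ is an equator or a Clifford hypersurface. No lower bound on $S$ is assumed. Linear growth in $n$ is the optimal order of the gap, and for immersions there is no gap at all. More generally, if $S\le Kn$, we show that the mean value of $S$ already exceeds $(1+c)n$, with the same exceptions and an explicit $c>0$ depending only on $K$.
\end{abstract}

\maketitle

\section{Introduction}

The simplest minimal hypersurfaces of the sphere can be recognized from the size of their curvature. Let $M^n\to\Sph^{n+1}$, $n\ge2$, be a closed connected minimal hypersurface with shape operator $A$, and put $S=|A|^2$. The scalar curvature of $M$ is $n(n-1)-S$. We have $S=0$ on an equator, and $S=n$ on the Clifford hypersurfaces
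\[
\Sph^k\bigl(\sqrt{k/n}\bigr)\times\Sph^{n-k}\bigl(\sqrt{(n-k)/n}\bigr),\qquad 1\le k\le n-1 .
\]
The first pinching theorem is due to Simons~\cite{Si}, Chern--do Carmo--Kobayashi~\cite{CDK} and Lawson~\cite{La}:

\smallskip
{\it If $S\le n$, then $M$ is an equator or covers a Clifford hypersurface.}

\smallskip
Chern's conjecture, and the problems that grew out of it, concern what happens above $n$.

\smallskip
\noindent{\bf Question 1.}
{\it How large can $\delta(n)$ be taken so that $n\le S\le n+\delta(n)$ implies $S\equiv n$?}

\smallskip
The next value is expected to be $2n$. For constant $S$, the first gap was found by Peng and Terng~\cite{PT1}, and Yang and Cheng~\cite{YC} reached $n/3$; see \cite{Chen,CLWY} for recent improvements. For nonconstant $S$, Peng and Terng~\cite{PT2} treated $n\le5$. Ding and Xin~\cite{DX} obtained a gap in every dimension, equal to $n/23$ for $n\ge6$, and Lei, Xu and Xu~\cite{LXX} enlarged it to $n/18$.

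Unlike the first pinching theorem, all these results need the pointwise lower bound $S\ge n$. It cannot be dropped, because Otsuki's immersed hypersurfaces~\cite{Ot} have $\max S$ arbitrarily close to $n$ (Example~\ref{ex:otsuki}). Since those examples are not embedded, one may ask the following.

\smallskip
\noindent{\bf Question 2.}
{\it Is there $\delta(n)>0$ such that every embedded $M$ with $S\le n+\delta(n)$ is an equator or a Clifford hypersurface?}

\smallskip
This was answered affirmatively only very recently. Cui and Wang~\cite{CuW} deduced it from a dimension-dependent gap for the first eigenvalue of the Jacobi operator. Another dimension-dependent gap is proved in \cite{Gap}, by parametrizing $M$ globally over a Clifford hypersurface. To our knowledge, the correct order of $\delta(n)$ was not known.

\smallskip
\noindent{\bf Question 3.}
{\it Can one take $\delta(n)=cn$ in Question~2, with $c>0$ independent of $n$?}

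\smallskip
We show that the answer is yes.

\begin{theorem}\label{thm:A}
Let $M^n\subset\Sph^{n+1}$, $n\ge2$, be a closed connected embedded minimal hypersurface. If
\[
S\le(1+10^{-10})\,n,
\]
then $M$ is an equator or a Clifford hypersurface.
\end{theorem}

In fact only the mean value of $S$ has to be close to $n$, as long as $S/n$ is bounded. For $K\ge1$ we put
\begin{equation}\label{eq:cK}
c(K)=10^{-9}K^{-4}\,9^{-K}.
\end{equation}

\begin{theorem}\label{thm:B}
Let $M^n\subset\Sph^{n+1}$, $n\ge2$, be a closed connected embedded minimal hypersurface, and let $K\ge1$. If
\begin{equation}\label{eq:hyp}
S\le Kn\qquad\text{and}\qquad \frac1{\vol(M)}\int_MS\,dv\le\bigl(1+c(K)\bigr)n,
\end{equation}
then $M$ is an equator or a Clifford hypersurface.
\end{theorem}

The Jacobi operator $J=-\Delta-S-n$ of a Clifford hypersurface has first eigenvalue $-2n$. Under a bound on $S/n$, the gap of \cite{CuW} below this value is also linear.

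\begin{corollary}\label{cor:jacobi}
Let $M$ be a closed connected embedded minimal hypersurface with $S\le Kn$, $K\ge1$, which is neither an equator nor a Clifford hypersurface. Then $\lambda_1(J)<-(2+c(K))\,n$.
\end{corollary}

The order $n$ in Theorem~\ref{thm:A} is best possible, since embedded examples with $S\equiv3n$ exist in all even dimensions $n\ge4$ (Example~\ref{ex:iso}). The numerical constants are not optimized. In particular, we do not prove that the next value is $2n$. The role of the first condition in \eqref{eq:hyp} is discussed in Example~\ref{ex:susp}.

\smallskip
\noindent{\it Comparison with earlier proofs.}
The method of \cite{PT2,DX,LXX} integrates the Bochner formula for $\nabla A$, and uses $S\ge n$ to control a term $|\nabla S|^2$. The argument of \cite{Gap} combines integral identities and eigenvalue estimates with a global parametrization and the local rigidity of Clifford hypersurfaces. We also begin with integral estimates, but we never show that $M$ is pointwise close to a model. Instead we count eigenvalues.

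The first ingredient is the inequality
\begin{equation}\label{eq:intro-rev}
\int_M|\nabla h|^2+(S-n)h^2\,dv\ge0\qquad\text{for all }h\in C^\infty(M),
\end{equation}
valid on every embedded $M$ other than an equator. It comes from the two-point method of Andrews~\cite{An}, Andrews--Langford--McCoy~\cite{ALM} and Brendle~\cite{Br1,Br2}. Under \eqref{eq:hyp}, it implies that $S-n$ and
\[
E=A^2-2\tau A-I
\]
are small in $L^2$ for a suitable constant $\tau$. Both vanish on a Clifford hypersurface.

The second ingredient is a square identity. To an eigenfunction $f$ with $\Delta f=-\lambda f$ we attach the map
\[
F=\nabla f+fx-\tau f\nu\colon M\to\R^{n+2},
\]
where $x$ is the position vector and $\nu$ is the unit normal. Proposition~\ref{prop:square} expresses the energy of $F$ by $\lambda$, $n$ and $\tau$, up to two error terms containing $E$ and $S-n$. Brendle's logarithmic Sobolev inequality~\cite{Br3} bounds these errors independently of the dimension. If $f$ is orthogonal to the coordinate functions, the Poincar\'e inequality for $F$ then forces $\lambda>3n/2$.

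It follows that $-\Delta-S$ has exactly one negative eigenvalue. A variant of an argument of Perdomo~\cite{Pe1} now shows that the mean value of $S$ is at most $n$, and \eqref{eq:intro-rev} gives $S\equiv n$. For other comparisons of the Laplace and Jacobi spectra, see Chen and Wang~\cite{ChW}. The eigenvalue following the coordinate functions was estimated for isoparametric hypersurfaces, by a different method, by Tang and Yan~\cite{TY}.

\medskip
\noindent{\it Organization of the rest of the paper.}
Section~\ref{sec:prelim} collects notation and the results that we quote. Section~\ref{sec:balls} contains the proof of \eqref{eq:intro-rev} and a volume bound. The $L^2$ estimates are derived in Section~\ref{sec:L2}, and the eigenvalue bound in Section~\ref{sec:square}. The theorems are proved in Section~\ref{sec:proof}. The examples are in the appendix.

\section{Preliminary}\label{sec:prelim}

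Throughout, $M^n\subset\Sph^{n+1}\subset\R^{n+2}$ is a closed connected embedded minimal hypersurface which is not totally geodesic. It has a global unit normal $\nu$, and we define $A$ by $d\nu=-A$. If $D$ denotes differentiation in $\R^{n+2}$, then
\begin{equation}\label{eq:gauss}
D_XY=\nabla_XY+\langle AX,Y\rangle\nu-\langle X,Y\rangle x
\end{equation}
for tangent fields $X,Y$. We identify symmetric endomorphisms with symmetric $2$-tensors. At a given point, $e_1,\dots,e_n$ is an orthonormal basis with $Ae_i=\kappa_ie_i$, and $h_{ijk}$, $h_{ijkl}$ are the components of $\nabla A$, $\nabla^2A$. By the Codazzi equation, $h_{ijk}$ is totally symmetric. We set
\[
V=S-n,\qquad f_3=\tr A^3,\qquad f_4=\tr A^4 .
\]
From now on, \emph{all integrals and all norms $\|\cdot\|_p$ refer to the probability measure $dv/\vol(M)$.}

We use the standard identities
\begin{gather}
\Delta x=-nx,\qquad \Delta\nu=-S\nu,\qquad \Delta A=-VA,\label{eq:basic}\\
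\Ric=(n-1)I-A^2,\qquad \dvg A=0,\qquad \dvg A^2=\tfrac12dS,\label{eq:ric}\\
h_{kkii}-h_{iikk}=(\kappa_k-\kappa_i)(1+\kappa_i\kappa_k).\label{eq:comm}
\end{gather}
Simons' identity, the last one in \eqref{eq:basic}, gives
\begin{equation}\label{eq:simons}
\int|\nabla A|^2=\int SV=\int V^2+n\int V .
\end{equation}
Since $\tr A=0$, we have (see \cite{Ok} for the second inequality)
\begin{equation}\label{eq:okumura}
\kappa_i^2\le\frac{n-1}nS,\qquad |f_3|\le\frac{n-2}{\sqrt{n(n-1)}}S^{3/2}.
\end{equation}
By the theorem of Choi and Wang~\cite{CW}, the first nonzero eigenvalue of $-\Delta$ on a closed embedded minimal hypersurface of $\Sph^{n+1}$ satisfies
\begin{equation}\label{eq:CW}
\lambda_1\ge n/2 .
\end{equation}

Let $P_t=e^{t\Delta}$ be the heat semigroup of $M$, and put
\[
\beta=\Bigl(\frac n{2\pi e}\Bigr)^{n/2}\vol(M),\qquad t_0=\frac{\log3}{2n}.
\]

\begin{lemma}\label{lem:hyper}
For every $u\in L^2(M)$ one has $\|P_{t_0}u\|_4^2\le\beta^{1/2}\|u\|_2^2$.
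\end{lemma}

\begin{proof}
Brendle~\cite{Br3} proved that on a closed $n$-dimensional submanifold $\Sigma$ of a Euclidean space, with mean curvature vector $\vec H$, every smooth $\rho>0$ with $\int_\Sigma\rho\,dv_\Sigma=1$ satisfies
\[
\int_\Sigma\rho\Bigl(\log\rho+n+\frac n2\log(4\pi)\Bigr)dv_\Sigma\le\int_\Sigma\Bigl(\frac{|\nabla\rho|^2}\rho+\rho|\vec H|^2\Bigr)dv_\Sigma .
\]
We take $\Sigma=\sqrt{2n}\,M$, for which $|\vec H|^2=n/2$, and $\rho=h^2/\vol(\Sigma)$ with $\|h\|_2=1$. Scaling back to $M$, we get
\[
\int h^2\log h^2\le\frac2n\int|\nabla h|^2+\log\beta .
\]
By Gross's theorem \cite{Gr}, \cite[Sect.~5.2]{BGL}, this inequality implies $\|P_t\|_{L^p\to L^q}\le\beta^{1/p-1/q}$ when $1<p<q$ and $e^{2nt}=\frac{q-1}{p-1}$. We choose $p=2$ and $q=4$.
\end{proof}

\section{Tangent balls and an integral inequality}\label{sec:balls}

For distinct points $p,q\in M$, let
\[
k(p,q)=\frac{\langle\nu(p),q\rangle}{1-\langle p,q\rangle},\qquad
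k_+(p)=\sup_{q\ne p}k(p,q),\qquad k_-(p)=\sup_{q\ne p}\bigl(-k(p,q)\bigr).
\]
The numbers $k_\pm(p)$ are the curvatures of the largest balls that touch $M$ at $p$ from the two sides. Since $M$ is embedded, $k$ extends continuously to the compact space obtained from $M\times M$ by replacing the diagonal with the unit tangent bundle. Its value at a unit vector $e$ is $A(e,e)$. Hence $k_\pm$ are finite and upper semicontinuous, and
\[
-k_-\le\kappa_i\le k_+\qquad\text{for all }i.
\]

The next lemma is a form of the differential inequality in \cite{An,ALM,Br1,Br2}. We give the proof, because we need the exact gradient term.

\begin{lemma}\label{lem:support}
For every $p\in M$ there are a smooth function $u\le k_+$ near $p$ and real numbers $a_1,\dots,a_n$ such that, at $p$,
\begin{equation}\label{eq:support}
u=k_+,\qquad \nabla_iu=(k_+-\kappa_i)a_i,\qquad \Delta u+Vu=2\sum_i(k_+-\kappa_i)a_i^2 .
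\end{equation}
\end{lemma}

\begin{proof}
Write $k=k_+(p)$ and $z=kp+\nu(p)$. By the definition of $k_+$,
\begin{equation}\label{eq:ball}
\langle z,q\rangle\le k=\langle z,p\rangle\qquad\text{for all }q\in M.
\end{equation}

\smallskip
\noindent\emph{Case 1: $k=k(p,q)$ for some $q\ne p$.}
Equality holds in \eqref{eq:ball} at $q$, so $z\perp T_qM$. The reflection $\mathcal R$ of $\R^{n+2}$ in the hyperplane $(p-q)^\perp$ fixes $z$ and maps $p$ to $q$. It therefore maps $T_pM=\{p,z\}^\perp$ onto $T_qM$. Near $p$ we define
\[
y=\exp_q\circ\,\mathcal R\circ\exp_p^{-1},\qquad r=1-\langle x,y\rangle,\qquad N=\langle\nu,y\rangle,\qquad u=N/r .
\]
Then $u\le k_+$, with equality at $p$. Put $a_i=\langle q,e_i\rangle/r(p)$. At $p$ we have
\[
\nabla_iy=\mathcal Re_i=e_i+a_i(p-q),\qquad \langle e_i,\nabla_iy\rangle=1-ra_i^2,\qquad \Delta y=-nq,
\]
where the last identity expresses the minimality of $M$ at $q$. Using \eqref{eq:basic}, we find at $p$
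\begin{align*}
\nabla_ir&=-2ra_i, & \Delta r&=-2nr+2r\sum_ia_i^2,\\
\nabla_iN&=-(k+\kappa_i)ra_i, & \Delta N&=-(S+n)kr+2r\sum_i\kappa_ia_i^2 .
\end{align*}
Now $r\nabla u=\nabla N-k\nabla r$ and $r\Delta u=\Delta N-k\Delta r-2\langle\nabla u,\nabla r\rangle$ give \eqref{eq:support}.

\smallskip
\noindent\emph{Case 2: there is no such $q$.}
Then $k$ is the largest principal curvature at $p$. Let $W$ be its eigenspace, and order the basis so that $e_1\in W$. Let $\gamma$ be the geodesic of $M$ starting at $p$ with unit velocity $e\in W$. By \eqref{eq:gauss},
\[
\langle z,\gamma(s)\rangle=k+\tfrac16\nabla A(e,e,e)\,s^3+O(s^4).
\]
Hence \eqref{eq:ball} gives $\nabla A(e,e,e)=0$. By polarization, $h_{11i}=0$ whenever $e_i\in W$. We can therefore choose $a_i$ with $h_{11i}=(k-\kappa_i)a_i$ for all $i$, and with $a_i=0$ for $e_i\in W$.

Extend the $e_i$ by parallel transport along geodesics from $p$, and let $s_1,\dots,s_n$ be the corresponding normal coordinates. Put
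\[
X=e_1+s_1\sum_ia_ie_i,\qquad u=\frac{A(X,X)}{|X|^2}=k+\frac{(A-kI)(X,X)}{1+s_1^2\sum_ia_i^2}.
\]
Then $u\le\max_i\kappa_i\le k_+$. Differentiating along the coordinate geodesics, we obtain $\nabla_iu=h_{11i}$ and
\[
\Delta u=(\Delta A)(e_1,e_1)+4\sum_ia_ih_{11i}-2\sum_i(k-\kappa_i)a_i^2=-Vk+2\sum_i(k-\kappa_i)a_i^2
\]
at $p$. This is \eqref{eq:support}.
\end{proof}

\begin{proposition}\label{prop:rev}
For every $h\in C^\infty(M)$,
\begin{equation}\label{eq:rev}
\int|\nabla h|^2+Vh^2\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma$ be the lowest eigenvalue of $-\Delta+V$, with eigenfunction $\psi>0$. The closed one-form $\eta=d\log\psi$ solves
\begin{equation}\label{eq:riccati}
\dvg\eta+|\eta|^2=V-\sigma .
\end{equation}
The function $w=k_++k_-$ is upper semicontinuous, and it is positive wherever $A\ne0$. So $\psi w$ attains a positive maximum at some point $p$.

Apply Lemma~\ref{lem:support} at $p$ for the two normals $\nu$ and $-\nu$, and let $u$ be the sum of the two resulting functions. Then $u\le w$ near $p$ and $u(p)=w(p)$. For some numbers $a_i,b_i$ we have at $p$
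\begin{align*}
\nabla_iu&=(k_+-\kappa_i)a_i+(k_-+\kappa_i)b_i,\\
\Delta u+Vu&=2\sum_i\bigl((k_+-\kappa_i)a_i^2+(k_-+\kappa_i)b_i^2\bigr).
\end{align*}
For each $i$, the weights $k_+-\kappa_i$ and $k_-+\kappa_i$ are nonnegative and add up to $u(p)$. The Cauchy--Schwarz inequality gives $\Delta u+Vu\ge2|\nabla u|^2/u$, that is,
\[
\Delta\log u\ge|\nabla\log u|^2-V\qquad\text{at }p.
\]
Since $\psi u$ has a local maximum at $p$, we have $d\log u=-\eta$ there. By \eqref{eq:riccati},
\[
0\ge\Delta\log u+\dvg\eta\ge|\eta|^2-V+\dvg\eta=-\sigma .
\]
Thus $\sigma\ge0$.
\end{proof}

\begin{remark}
The case $h=1$ of \eqref{eq:rev} reads $\int S\ge n$, an inequality conjectured by Perdomo~\cite{Pe2}. Proposition~\ref{prop:rev} is only a tool here, and we make no claim of priority for it.
\end{remark}

Next we bound the volume. The first step of the proof says that the normal injectivity radius of $M$ is controlled by its curvature. This fact is known; see Howard~\cite{Ho} and Duncan--Sire--Spruck~\cite{DSS}.

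\begin{lemma}\label{lem:volume}
If $K\ge1$ and $S\le Kn$, then $\beta\le9\sqrt K$.
\end{lemma}

\begin{proof}
Put $\Lambda=\sqrt{Kn}$. We claim that $k_\pm\le\Lambda$. By symmetry it is enough to consider $k_+$. Suppose that $k=\max k_+=k_+(p)>\Lambda$. Then $k>\kappa_i$ for all $i$, so we are in Case~1 of Lemma~\ref{lem:support}. The function $u$ constructed there has a local maximum at $p$, and hence all $a_i$ vanish. It follows that $T_qM=T_pM$ and
\[
q=\cos\ell\;p+\sin\ell\;\nu(p),\qquad k\sin\ell=1+\cos\ell,\qquad 0<\ell<\pi .
\]
The function $(p',q')\mapsto\langle kp'+\nu(p'),q'\rangle$ on $M\times M$ attains its maximum $k$ at $(p,q)$. Move $p'$ and $q'$ along the geodesics with initial velocities $\frac k{k-\kappa_i}e_i$ and $e_i$. By \eqref{eq:gauss} and the minimality of $M$ at $q$, the sum over $i$ of the second derivatives is
\[
k^2\sum_i\frac{\kappa_i\sin\ell-\cos\ell}{k-\kappa_i}+2nk-nk
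=k^2\sum_i\frac1{k-\kappa_i}-nk\cos\ell .
\]
Since $\sum_i\kappa_i=0$, convexity gives $\sum_i(k-\kappa_i)^{-1}\ge n/k$. So the sum is at least $nk(1-\cos\ell)>0$. This contradiction proves the claim.

Let $\Lambda|\tan t|<1$ and $|t|<\pi/2$. By the claim, $\langle\cos t\,p+\sin t\,\nu(p),q\rangle<\cos t$ for all $q\in M\setminus\{p\}$. Thus $p$ is the unique point of $M$ nearest to $\cos t\,p+\sin t\,\nu(p)$, and the normal exponential map is injective for these $t$.

For $|t|\le1/(2\Lambda)$ we have $\Lambda|\tan t|\le0.55$. We also have $\log(1-s)\ge-s-s^2$ for $|s|\le0.55$. So the Jacobian of the normal exponential map satisfies
\[
\cos^nt\prod_i(1-\kappa_i\tan t)\ge\Bigl(1-\frac{nt^2}2\Bigr)e^{-S\tan^2t}\ge\frac78e^{-0.31}>\frac12 .
\]
Therefore $\vol(M)\le2\Lambda\vol(\Sph^{n+1})$. Finally, $\vol(\Sph^{n+1})=2\pi^{n/2+1}/\Gamma(\frac n2+1)$ and $\Gamma(\frac n2+1)\ge\sqrt{\pi n}\,(\frac n{2e})^{n/2}$. Hence $\beta\le4\sqrt{\pi K}\le9\sqrt K$.
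\end{proof}

\section{Integral estimates for the second fundamental form}\label{sec:L2}

From now on we assume that $S\le Kn$ with $K\ge1$, and we write
\[
\varepsilon=\frac1n\int V .
\]
By Proposition~\ref{prop:rev}, $\varepsilon\ge0$. The second condition in \eqref{eq:hyp} says that $\varepsilon\le c(K)$.

\begin{lemma}\label{lem:V}
We have
\begin{equation}\label{eq:V}
\int V^2\le7K\varepsilon n^2,\qquad \int|\nabla A|^2\le8K\varepsilon n^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h=(3Kn-V)^{1/2}$. Since $h^2\ge2Kn$ and $|\nabla S|^2\le4S|\nabla A|^2$, we have $|\nabla h|^2\le\frac12|\nabla A|^2$. By \eqref{eq:rev} and \eqref{eq:simons},
\[
0\le\frac12\Bigl(\int V^2+\varepsilon n^2\Bigr)+3K\varepsilon n^2-\int V^2 .
\]
Hence $\int V^2\le(6K+1)\varepsilon n^2$. The second estimate follows from \eqref{eq:simons}.
\end{proof}

The following identity is due to Peng and Terng~\cite{PT2}.

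\begin{lemma}\label{lem:PT}
We have
\begin{equation}\label{eq:PT}
\int\bigl(Sf_4-f_3^2-S^2\bigr)=\int\Bigl(\sum_{i,j,k}(\kappa_i^2-2\kappa_i\kappa_j)h_{ijk}^2+\frac14|\nabla S|^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $f_3$ and $S$ twice, we get
\begin{align*}
\tfrac13\langle A,\nabla^2f_3\rangle&=\sum_{i,k}\kappa_i\kappa_k^2h_{kkii}+2\sum_{i,j,k}\kappa_i\kappa_jh_{ijk}^2,\\
\tfrac12\langle A^2,\nabla^2S\rangle&=\sum_{i,k}\kappa_i\kappa_k^2h_{iikk}+\sum_{i,j,k}\kappa_i^2h_{ijk}^2 .
\end{align*}
By \eqref{eq:ric}, the left-hand sides have integrals $0$ and $-\frac14\int|\nabla S|^2$. By \eqref{eq:comm},
\[
\sum_{i,k}\kappa_i\kappa_k^2(h_{kkii}-h_{iikk})=Sf_4-f_3^2-S^2 .
\]
Subtracting the two formulas and integrating gives \eqref{eq:PT}.
\end{proof}

We now define
\begin{equation}\label{eq:tauE}
\tau=\frac1{2n}\int f_3,\qquad E=A^2-2\tau A-I .
\end{equation}

\begin{proposition}\label{prop:E}
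If $9K\varepsilon\le1$, then
\begin{equation}\label{eq:E}
\tau^2\le\frac{n-2}4+5K\varepsilon n\le n,\qquad \|E\|_2\le30K^{3/2}\varepsilon^{1/2}n .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:V}, $\int S^2\le(1+9K\varepsilon)n^2$. Hence \eqref{eq:okumura} and H\"older's inequality give
\[
\tau^2\le\frac{(n-2)^2}{4(n-1)}(1+9K\varepsilon)^{3/2}\le\frac{n-2}4(1+18K\varepsilon).
\]
This proves the first assertion. It follows that $|E|\le S+2|\tau|S^{1/2}+n^{1/2}\le4Kn$ everywhere.

The Gram determinant $G=S|E|^2-\langle A,E\rangle^2$ does not change when a multiple of $A$ is added to $E$. Therefore
\[
G=S|A^2-I|^2-f_3^2=\bigl(Sf_4-f_3^2-S^2\bigr)-SV .
\]
The integrand on the right of \eqref{eq:PT} is at most $4S|\nabla A|^2$, and $\int SV\ge0$ by \eqref{eq:simons}. So \eqref{eq:V} gives
\begin{equation}\label{eq:G}
\int G\le32K^2\varepsilon n^3 .
\end{equation}
Next, $|\nabla f_3|\le3Kn|\nabla A|$, and $2n\tau$ is the mean value of $f_3$. By \eqref{eq:CW} and \eqref{eq:V},
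\begin{equation}\label{eq:f3}
\int(f_3-2n\tau)^2\le\frac2n\int|\nabla f_3|^2\le144K^3\varepsilon n^3 .
\end{equation}

We have $n|E|^2=G+\langle A,E\rangle^2-V|E|^2$, where
\[
\langle A,E\rangle=(f_3-2n\tau)-2\tau V,\qquad |V||E|^2\le4Kn|V||E|\le\frac n2|E|^2+8K^2nV^2 .
\]
Using $\tau^2\le n$ together with \eqref{eq:V}, \eqref{eq:G} and \eqref{eq:f3}, we conclude that
\[
\frac n2\int|E|^2\le\int\Bigl(G+2(f_3-2n\tau)^2+16K^2nV^2\Bigr)\le(32+288+112)K^3\varepsilon n^3 .
\]
Thus $\int|E|^2\le864K^3\varepsilon n^2$.
\end{proof}

\section{A square identity and an eigenvalue gap}\label{sec:square}

The functions $1,x_1,\dots,x_{n+2}$ are eigenfunctions of $\Delta$, so their orthogonal complement in $L^2(M)$ is invariant. Let $\lambda_*$ be the lowest eigenvalue of $-\Delta$ on this complement. Then
\begin{equation}\label{eq:lambda1}
\lambda_1=\min\{\lambda_*,n\}.
\end{equation}
Our aim is to show that $\lambda_*>3n/2$ under \eqref{eq:hyp}.

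\begin{proposition}\label{prop:square}
Let $\Delta f=-\lambda f$ and $\|f\|_2=1$. Then the map $F=\nabla f+fx-\tau f\nu$ satisfies
\begin{equation}\label{eq:square}
\int|DF|^2=\lambda^2-(n-1)\lambda+n+\tau^2(\lambda+n)+2\int E(\nabla f,\nabla f)+\tau^2\int Vf^2 .
\end{equation}
If moreover $\int fx=0$, then
\begin{equation}\label{eq:poincare}
\int|DF|^2\ge\lambda_1(\lambda+1).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:gauss}, for a tangent vector $X$,
\[
D_XF=(\nabla^2f+fI+\tau fA)X+\langle A\nabla f-\tau\nabla f,X\rangle\,\nu .
\]
Hence
\[
|DF|^2=|\nabla^2f+fI+\tau fA|^2+|A\nabla f-\tau\nabla f|^2 .
\]
Bochner's formula and \eqref{eq:ric} give
\[
\int|\nabla^2f|^2=\lambda^2-(n-1)\lambda+\int|A\nabla f|^2,\qquad
\int f\langle A,\nabla^2f\rangle=-\int A(\nabla f,\nabla f).
\]
Expanding the two squares and using $\tr A=0$, we obtain
\[
\int|DF|^2=\lambda^2-(n+1)\lambda+n+\tau^2\lambda+\tau^2\int Sf^2+2\int(A^2-2\tau A)(\nabla f,\nabla f).
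\]
Since $S=n+V$ and $A^2-2\tau A=I+E$, this is \eqref{eq:square}.

Suppose that $\int fx=0$. The $\alpha$-th component of $\nabla f$ in $\R^{n+2}$ is $\langle\nabla f,\nabla x_\alpha\rangle$, whose integral is $n\int fx_\alpha=0$. So $\int F=-\tau\int f\nu$, and $|\int F|^2\le\tau^2$. On the other hand, $\int|F|^2=\lambda+1+\tau^2$. The Poincar\'e inequality, applied to each component of $F$, gives \eqref{eq:poincare}.
\end{proof}

To estimate the last two terms of \eqref{eq:square}, we need $L^4$ bounds that do not depend on $n$. Put
\[
C_K=3^{K+3/2}K^{1/4},
\]
and let $\mathcal W$ be the sum of the eigenspaces of $-\Delta-S$ with nonpositive eigenvalues.

\begin{lemma}\label{lem:L4}
The following estimates hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\Delta f=-\lambda f$ with $\lambda\le3n/2$ and $\|f\|_2=1$, then $\|f\|_4^2\le C_K$ and $\|\nabla f\|_4^2\le C_K\lambda$.
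\item If $f\in\mathcal W$ and $\|f\|_2=1$, then $\|f\|_4^2\le C_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:hyper} and~\ref{lem:volume},
\begin{equation}\label{eq:24}
\|P_{t_0}u\|_4^2\le3K^{1/4}\|u\|_2^2,\qquad e^{2nt_0}=3 .
\end{equation}

(a) Since $f=e^{\lambda t_0}P_{t_0}f$, we get $\|f\|_4^2\le3^{5/2}K^{1/4}\le C_K$. By \eqref{eq:ric} and \eqref{eq:okumura}, $\Ric\ge-(K-1)n$. This implies the gradient estimate $|\nabla P_tf|\le e^{(K-1)nt}P_t|\nabla f|$; see \cite[Sect.~3.2]{BGL}. Therefore
\[
|\nabla f|\le e^{(K+1/2)nt_0}P_{t_0}|\nabla f|,
\]
and \eqref{eq:24} gives $\|\nabla f\|_4^2\le C_K\lambda$.

(b) We can write $f=e^{t_0(\Delta+S)}u$ with $u\in\mathcal W$ and $\|u\|_2\le1$. By the maximum principle, $|f|\le e^{Knt_0}P_{t_0}|u|$. Hence $\|f\|_4^2\le3^{K+1}K^{1/4}\le C_K$.
\end{proof}

The constant \eqref{eq:cK} is chosen so that $\varepsilon\le c(K)$ implies $9K\varepsilon\le1$ and
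\begin{equation}\label{eq:theta}
\theta\coloneqq K^{3/2}C_K\,\varepsilon^{1/2}\le3^{3/2}\cdot10^{-9/2}<\frac1{6000}.
\end{equation}

\begin{proposition}\label{prop:gap}
If $n\ge3$ and $\varepsilon\le c(K)$, then $\lambda_*>3n/2$.
\end{proposition}

\begin{proof}
Suppose that $\lambda=\lambda_*\le3n/2$. By \eqref{eq:CW}, $\lambda\ge n/2$. Let $f$ be a corresponding eigenfunction with $\|f\|_2=1$ and $\int fx=0$. Define
\[
Q(\lambda)=(\lambda+1)\min\{\lambda,n\}-\lambda^2+(n-1)\lambda-n-\frac{n-2}4(\lambda+n).
\]
By \eqref{eq:lambda1} and Proposition~\ref{prop:square},
\[
Q(\lambda)\le\Bigl(\tau^2-\frac{n-2}4\Bigr)(\lambda+n)+2\|E\|_2\|\nabla f\|_4^2+\tau^2\|V\|_2\|f\|_4^2 .
\]
We estimate the three terms by \eqref{eq:V}, \eqref{eq:E} and Lemma~\ref{lem:L4}(a). The first is at most $13K\varepsilon n^2\le\theta n^2$. The second is at most $90\theta n^2$, and the third is at most $3\theta n^2$. By \eqref{eq:theta},
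\begin{equation}\label{eq:Qupper}
Q(\lambda)\le94\,\theta n^2<\frac{n^2}{24}.
\end{equation}

On the other hand, $Q$ is affine on $[n/2,n]$ and concave on $[n,3n/2]$, and
\[
Q(n/2)=Q(3n/2)=\frac{n(n-2)}8,\qquad Q(n)=\frac{n^2}2 .
\]
Hence $Q\ge n(n-2)/8\ge n^2/24$ on $[n/2,3n/2]$. This contradicts \eqref{eq:Qupper}.
\end{proof}

\section{Rigidity: Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

We first transfer the eigenvalue gap to the operator $-\Delta-S$. Let $\varphi>0$ be its first eigenfunction.

\begin{lemma}\label{lem:index}
If $n\ge3$ and $\varepsilon\le c(K)$, then
\begin{equation}\label{eq:index}
\int|\nabla f|^2-Sf^2\ge0\qquad\text{whenever}\quad\int f\varphi=0 .
\end{equation}
\end{lemma}

\begin{proof}
If $\dim\mathcal W\ge n+4$, then some $f\in\mathcal W$ with $\|f\|_2=1$ is orthogonal to $1,x_1,\dots,x_{n+2}$. By Proposition~\ref{prop:gap}, \eqref{eq:V} and Lemma~\ref{lem:L4}(b),
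\[
\frac{3n}2<\int|\nabla f|^2\le\int Sf^2\le n+\|V\|_2\|f\|_4^2\le(1+3\theta)n .
\]
This contradicts \eqref{eq:theta}. Thus $\dim\mathcal W\le n+3$.

By \eqref{eq:basic}, the $n+2$ components of $\nu$ lie in the kernel of $-\Delta-S$. They are linearly independent. Indeed, suppose that $\langle\nu,v\rangle\equiv0$ for a vector $v\ne0$. The function $u=\langle x,v\rangle$ is not identically zero, since $M$ is not an equator, and $\nabla^2u=-uI$ by \eqref{eq:gauss}. By Obata's theorem~\cite{Ob}, $M$ is then isometric to the unit sphere. The Gauss equation gives $S\equiv0$, which we have excluded.

Since $\int S>0$, the eigenvalue of $\varphi$ is negative. So $\varphi$ and the components of $\nu$ span $\mathcal W$, and there is no other negative eigenvalue. This proves \eqref{eq:index}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $M$ is not an equator. It suffices to show that $\varepsilon=0$. Then $S\equiv n$ by Lemma~\ref{lem:V}, and the embedded hypersurface $M$ is a Clifford hypersurface by \cite{CDK,La}.

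Let $n\ge3$. Put $b=\int\varphi x/\int\varphi\in\R^{n+2}$, so that $|b|<1$. The components of $x-b$ are orthogonal to $\varphi$. We apply \eqref{eq:index} to them and add the results. Since $\int x=0$,
\begin{equation}\label{eq:final}
0\le n-\int S|x-b|^2=-n|b|^2-\int V|x-b|^2 .
\end{equation}
The function $h=|x-b|$ is smooth. With $s=\langle x,b\rangle$, it satisfies
\[
|\nabla h|^2\le\frac{|b|^2-s^2}{1-2s+|b|^2}=|b|^2-\frac{(s-|b|^2)^2}{h^2}\le|b|^2 .
\]
By Proposition~\ref{prop:rev}, the right-hand side of \eqref{eq:final} is therefore at most $-(n-1)|b|^2$. Hence $b=0$. Now \eqref{eq:final} says that $\int V\le0$, and so $\varepsilon=0$.

Let $n=2$, and let $\gamma$ be the genus of $M$. By the Gauss--Bonnet formula, $2\varepsilon\vol(M)=8\pi(\gamma-1)$. The Yang--Yau inequality $\lambda_1\vol(M)\le8\pi(\gamma+1)$ \cite{YY} and \eqref{eq:CW} give $\vol(M)\le8\pi(\gamma+1)$. If $\gamma\ge2$, then $\varepsilon\ge\frac16>c(K)$. Hence $\gamma\le1$, and again $\varepsilon=0$.
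\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $K=1+10^{-10}$ we have $c(K)>10^{-10}$. So $S\le Kn$ implies both conditions in \eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jacobi}]
The constant test function gives $\lambda_1(J)\le-n-\int S$. By Theorem~\ref{thm:B}, $\int S>(1+c(K))n$.
\end{proof}

\section{Appendix: Examples}

The three classical examples below show the limits of Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Embeddedness is necessary}

\begin{example}\label{ex:otsuki}
Otsuki~\cite{Ot} described the minimal hypersurfaces of $\Sph^{n+1}$ that are invariant under $O(n)$. Their profile curves form a one-parameter family, which tends to the circle generating the Clifford hypersurface $\Sph^1\times\Sph^{n-1}$. In this limit $S\to n$ uniformly. The angle swept out during one period of the profile is continuous in the parameter and tends to $\sqrt2\pi$, without being constant near the limit. The curve closes up whenever this angle is a rational multiple of $2\pi$. Hence there are closed immersed minimal hypersurfaces, not covering a Clifford hypersurface, with $\max S$ arbitrarily close to $n$. See also \cite{CuW,Gap}.
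\end{example}

\subsection{The order of the gap is optimal}

\begin{example}\label{ex:iso}
A minimal isoparametric hypersurface with $g$ distinct principal curvatures is embedded and has $S\equiv(g-1)n$; see \cite{PT1}. For every $m\ge1$ there is one with $g=4$ and multiplicities $1,m,1,m$, so that $n=2m+2$. Thus the gap in Question~2 is less than $2n$ for every even $n\ge4$. Cartan's examples with $g=3$ show that it is less than $n$ for $n=3,6,12,24$.
\end{example}

\subsection{The pointwise bound in Theorem \ref{thm:B}}

\begin{example}\label{ex:susp}
Let $n\ge3$, and let $M_0\subset\Sph^n$ be a Clifford hypersurface of dimension $n-1$. Its suspension
\[
\{(\sin t\;y,\cos t):y\in M_0,\ 0<t<\pi\}\subset\Sph^{n+1}
\]
is embedded and minimal, and its closure has two singular points. We have $S=(n-1)/\sin^2t$, and the mean value of $S$ is
\[
(n-1)\frac{\int_0^\pi\sin^{n-3}t\,dt}{\int_0^\pi\sin^{n-1}t\,dt}=\frac{(n-1)^2}{n-2}=n+\frac1{n-2}.
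\]
So there is no linear gap for the mean value of $S$ once point singularities are allowed. The example is not smooth, but it shows that the bound $S\le Kn$ cannot be removed from Theorem~\ref{thm:B} by an argument that tolerates such singularities.
\end{example}

\end{document}
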